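\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Randomized Taxis and Small Set Chasing in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the hard $k$-taxi problem, $k$ taxis serve rides online and pay only for empty travel. A basic special case is small set chasing, also known as layered graph traversal, where a searcher must repeatedly move into a set of at most $k$ points. Its randomized competitive ratio is $\Theta(k^2)$ in general metric spaces.

We show that on the real line, and in Euclidean space of any dimension, this ratio is $\Theta(k^{3/2})$. The constants do not depend on the dimension. In $\ell_q$ with $2\le q<\infty$ the ratio is $\Theta(k^{2-1/q})$. The algorithm slows down the candidate offline paths until they are nearly straight at most scales, and then follows a nonlinear electrical flow on the tree that they form.

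For the hard $k$-taxi problem on the line, we obtain a randomized lower bound of $\Omega(k^{3/2})$, which holds however many extra taxis the online algorithm has. We prove the matching upper bound, in every Euclidean space, for the request sequences that one additional taxi would make free. We do not prove it for arbitrary sequences.
\end{abstract}

\section{Introduction}

The $k$-taxi problem \cite{FRR} asks for an online rule to dispatch $k$ vehicles in a metric space. Each request names a pick-up point $s$ and a drop-off point $t$, and some taxi must drive to $s$ and then to $t$ before the next request is shown. In the \emph{hard} version only the drive to $s$ is charged. Coester and Koutsoupias \cite{CK} proved that its competitive ratio is at least $2^k-1$ against adaptive adversaries. They asked how much randomization can gain against oblivious adversaries, and they pointed to two spaces of particular interest: the line, which models elevators, and the plane with the Manhattan distance.

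Their lower bounds use request sequences of a special kind. Call a sequence \emph{almost free} if it can be served at cost zero once a single taxi is added to the initial configuration at a suitable point. On such a sequence there are always $k+1$ relevant positions, and the algorithm only decides which of them to leave vacant. This is an instance of \emph{small set chasing} \cite{CL}: a searcher receives sets of at most $k$ points, must move into each set when it arrives, and pays the distance traveled.

The randomized competitive ratio of small set chasing is $\Theta(k^2)$ \cite{BCR22,BCR23}. The lower bound needs a space in which paths can move apart at full speed on $k$ nested scales at once. Euclidean space has no room for this. We determine what the ratio is there.

\subsection{Previous results and related work}

On general metrics, Coester, Huang and Poon \cite{CHP} recently gave a $9^{k-1}$-competitive randomized algorithm for the hard $k$-taxi problem. Earlier algorithms were limited to $k\le3$ \cite{CK,CP} or to special trees, or had ratios depending on the size or aspect ratio of the space \cite{CK,BBCS,BCN,GKP}. The best lower bound against oblivious adversaries recorded in \cite{CP} is $\Omega(\log^2k)$. It is inherited from the $k$-server problem \cite{BCR23} and uses a specially constructed metric.

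Small set chasing in general metrics is equivalent to layered graph traversal \cite{PY,FFKRRV}. Its deterministic ratio is $\Theta(2^k)$ \cite{FFKRRV,CT}. Ramesh \cite{Ram} gave the first polynomial randomized bound. Bubeck, Coester and Rabani proved the upper bound $O(k^2)$ \cite{BCR22} and the matching lower bound \cite{BCR23}. We know of no better upper bound for the line or for Euclidean space. In normed spaces, Coester and Umenberger \cite{CU} studied both problems under smoothed requests, and Christianson \cite{Chr} used the construction of \cite{BCR23} to prove a lower bound for convex body chasing.

\subsection{Our results}

All ratios below are for randomized algorithms against oblivious adversaries.

\begin{theorem}\label{thm:chase}
The competitive ratio of chasing sets of at most $k$ points is $\Theta(k^{3/2})$ in every real Hilbert space of dimension at least one, with absolute constants. For each fixed $2\le q<\infty$, it is $\Theta(k^{2-1/q})$ in $\ell_q$.
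\end{theorem}

Thus the line is as hard as infinite-dimensional Hilbert space, and both are polynomially easier than general metrics. The same bounds hold for taxis.

\begin{theorem}\label{thm:free}
On almost free request sequences, the competitive ratio of the hard $k$-taxi problem is $\Theta(k^{3/2})$ in every real Hilbert space of dimension at least one, and $\Theta(k^{2-1/q})$ in $\ell_q$ for $2\le q<\infty$.
\end{theorem}

By equivalence of norms, the exponent is also $3/2$ in the Manhattan plane. For unrestricted sequences, a larger fleet does not remove the lower bound.

\begin{theorem}\label{thm:fleet}
For every $K\ge k$, an online algorithm with $K$ taxis on the real line has competitive ratio $\Omega(k^{3/2})$ against an offline solution with $k$ taxis. The constant is independent of $K$.
\end{theorem}

We do not obtain a matching algorithm for arbitrary taxi sequences; see Section~\ref{sec:concl}.

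Several ingredients come from earlier work. The evolving tree of shortest offline paths is from \cite{FFKRRV,BCR22}. Our flow rule is a nonlinear relative of the algorithm \textsc{Flow} of \cite{CK}, and Cosson and Massouli\'e \cite{CM} use a related electrical analysis on growing trees. The flatness numbers and their integral bound (Lemma~\ref{lem:dorr}) are classical \cite{Dor,Jon}. The fact that paths in a uniformly convex space cannot separate quickly at many scales is the idea behind Markov convexity \cite{LNP}. The random race between two branches in our lower bound is from \cite{BCR23}.

The new steps in the upper bound are an online change of time, which turns the integral bound into a pointwise one, and a potential that uses this to pay for movement. In the lower bound, we keep track of the price of making an instance drift in a prescribed direction.

\subsection{Preliminaries}

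Throughout, $X$ is a real Hilbert space and $q=2$, or $X=\ell_q$ with $2\le q<\infty$. Implied constants depend only on $q$. An algorithm is \emph{$\rho$-competitive} if its expected cost on every request sequence is at most $\rho\cdot\OPT+\beta$, where $\OPT$ is the optimal offline cost and $\beta$ does not depend on the sequence.

A chasing instance of \emph{width} $k$ is a sequence of nonempty sets $S_0,S_1,\ldots\subset X$ with $|S_0|=1$ and $|S_i|\le k$. A solution picks $y_i\in S_i$ and pays $\sum_i\|y_i-y_{i-1}\|$. To describe a randomized algorithm it suffices to choose online a distribution $\mu_i$ on each $S_i$. Moving according to an optimal coupling of $\mu_{i-1}$ and $\mu_i$ then has expected cost equal to their earthmover distance.

\subsection{Organization}

Section~\ref{sec:chase} proves Theorem~\ref{thm:chase}. The upper bound is in Subsections~\ref{sec:slow} and~\ref{sec:alg}, and the lower bound is in Subsection~\ref{sec:lb}. Section~\ref{sec:taxi} derives Theorems~\ref{thm:free} and~\ref{thm:fleet}.

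\section{Small set chasing}\label{sec:chase}

\subsection{Slowing down a path}\label{sec:slow}

A \emph{trajectory} is a continuous, piecewise affine map $z\colon\R\to X$ with finitely many pieces, each of speed $0$ or $1$, whose two unbounded pieces have speed $0$. For $h>0$ define
\[
\omega(t,h)=\frac1{h^{q+1}}\inf_{\ell\text{ affine}}\int_{t-h}^t\|z(s)-\ell(s)\|^q\,ds,
\qquad
Q(t)=\int_0^\infty\omega(t,h)\,\frac{dh}h .
\]
So $\omega(t,h)$ measures how far $z$ was from uniform motion during the last $h$ time units, and $Q(t)$ adds this up over all scales. Both depend only on $z$ up to time $t$.

Taking $\ell$ constant shows $\omega\le1$. The quantity $h\,\omega(t,h)^{1/q}$ is the distance in $L^q([0,1];X)$ from $s\mapsto z(t-sh)$ to the affine maps, so $\omega$ is locally Lipschitz on $\R\times(0,\infty)$. Moreover,
\begin{equation}\label{eq:mono}
h^{q+1}\omega(t,h)\le \tilde h^{q+1}\omega(\tilde t,\tilde h)\qquad\text{if }[t-h,t]\subseteq[\tilde t-\tilde h,\tilde t].
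\end{equation}

The first lemma is a one-dimensional form of Dorronsoro's inequality \cite{Dor}. We include a proof.

\begin{lemma}\label{lem:dorr}
For every trajectory $z$, the integral $\int_\R Q(t)\,dt$ is at most the length of $z$.
\end{lemma}
\begin{proof}
For a scalar function $v$ on $\R$, and for $h>0$ and $s\in[0,1]$, let
\[
Lv(t,h,s)=\frac1h\Bigl(s\int_{t-h}^tv-\int_{t-sh}^tv\Bigr).
\]
Then $|Lv|\le2s(1-s)\|v\|_\infty\le\frac12\|v\|_\infty$. For fixed $h$ and $s$, the map $L$ is a convolution in $t$. Its Fourier multiplier has absolute value
\[
\frac{|e^{-is\xi h}-(1-s)-se^{-i\xi h}|}{|\xi h|}\le\min\Bigl\{\frac{|\xi h|}8,\frac2{|\xi h|}\Bigr\}.
\]
For $\xi\ne0$, the square of the right side has integral $\frac14$ against $dh/h$. By Plancherel's theorem, $L$ has norm at most $\frac12$ from $L^2(dt)$ to $L^2(dt\,\frac{dh}h\,ds)$. By the Riesz--Thorin theorem, the same bound holds with exponent $q$.

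Choosing for $\ell$ the chord of $z$ over $[t-h,t]$ gives
\[
\omega(t,h)\le\int_0^1\|Lz'(t,h,s)\|^q\,ds.
\]
Apply the scalar bound to each coordinate and sum. In a Hilbert space, use an orthonormal basis of the finite-dimensional span of $z$. We get $\int Q\le\int\|z'\|^q$, which is the length of $z$.
\end{proof}

The value of $Q$ at a single moment can still be large. However, one straight move cannot raise it by much.

\begin{lemma}\label{lem:step}
There is a constant $Q_0$ with the following property. Suppose that $Q(t_0)\le1$, and that after time $t_0$ the trajectory traverses one segment and then stands still. Then $Q(t)\le Q_0$ for all $t\ge t_0$.
\end{lemma}
\begin{proof}
Let $\tau=t-t_0$, and first consider the scales $h\le\tau$. If the segment is not finished by time $t$, then $\omega(t,h)=0$. Otherwise let $t-c$ be the time at which it was finished. Then $\omega(t,h)=0$ for $h\le c$. For $h>c$, extending the segment affinely gives $\omega(t,h)\le(c/h)^{q+1}$. These scales contribute at most $1$ to $Q(t)$.

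Now let $h>\tau$. Take an affine map $\ell$, and write $g=z-\ell$ and $I=\int_{t_0-h}^{t_0}\|g\|^q$. In the infimum defining $\omega(t_0,h)$ we may assume $I\le h^{q+1}$. Then the mean of $\|g\|$ on $[t_0-h,t_0]$ is at most $h$. Averaging
\[
\tfrac h2\|\ell'\|\le\tfrac h2+\|g(s)\|+\|g(s+\tfrac h2)\|
\]
over $s\in[t_0-h,t_0-\frac h2]$ gives $\|\ell'\|\le5$. Thus $g$ is $6$-Lipschitz, and $\|g(t_0+s)\|\le\|g(t_0-s)\|+12s$ for $0\le s\le\tau$. It follows that
\[
\int_{t-h}^t\|g\|^q\le(1+2^q)I+24^q\tau^{q+1}.
\]
Hence $\omega(t,h)\le(1+2^q)\,\omega(t_0,h)+24^q(\tau/h)^{q+1}$. Integrating over $h>\tau$ completes the proof.
\end{proof}

Given points $y_0,y_1,\dots,y_n$, we define their \emph{slowed trajectory} as follows. It rests at $y_0$ until time $0$. For $i=1,\dots,n$, it moves straight to $y_i$ at unit speed and then waits until the first moment at which $Q\le1$. This moment exists: if the trajectory waited forever, $Q$ would be integrable by Lemma~\ref{lem:dorr}, and $Q$ is lower semicontinuous by Fatou's lemma. The \emph{duration} is the time at which the last wait ends. Appending a point leaves the trajectory unchanged up to that time.

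\begin{lemma}\label{lem:slow}
A slowed trajectory satisfies $Q(t)\le Q_0$ for all $t\in\R$. Its duration is at most twice its length.
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:step}. We have $Q>1$ during the waits, so Lemma~\ref{lem:dorr} bounds their total time by the length.
\end{proof}

\subsection{An optimally competitive algorithm}\label{sec:alg}

For each $y\in S_i$, choose a predecessor in $S_{i-1}$ on a cheapest solution that ends at $y$. Following predecessors gives a path from $S_0$ to $y$. The algorithm stores the slowed trajectories of these paths in a tree.

The tree has at most $k$ leaves. Its root has one child and every other internal node has two. Each node $a$ has a time $t_a$. The root has time $-1$, and times increase strictly away from the root. Each leaf $r$ carries a trajectory up to time $t_r$, and its \emph{position} is the value of this trajectory at $t_r$. All leaves below a node $a$ carry the same trajectory up to time $t_a$. Initially there is a single leaf, with time $0$, resting at the starting point.

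\paragraph{The distribution.}
Let $p=2k+q+4$. We define values $\varphi$ and $x$ from the leaves upwards. A leaf $b$ has $\varphi_b=0$. If $b$ has parent $a$, then
\[
x_b=t_b-t_a+\varphi_b .
\]
If $a$ has children $b$ and $b'$, then
\[
\varphi_a=\bigl(x_b^{-p}+x_{b'}^{-p}\bigr)^{-1/p}.
\]
For the root, $\varphi$ equals the value $x$ of its child. The root has mass $1$, and a child $b$ of $a$ has mass
\[
m_b=m_a\,(\varphi_a/x_b)^p .
\]
The masses of the leaves sum to $1$. They define our distribution on the positions of the leaves.

With $p=1$, the same recursion computes effective resistances. Let $\Phi$ be the value $\varphi$ of the root, and let $R$ be the corresponding value for $p=1$. Both are at most the smallest time difference between the root and a leaf.

\paragraph{Updating the tree.}
We use three operations.
\begin{itemize}
\item To \emph{extend} a leaf, let its time increase continuously along its trajectory.
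\item To \emph{delete} a leaf, extend it forever while its trajectory stands still. Its mass tends to $0$. In the limit, remove it and merge the two remaining edges at its parent.
\item To \emph{split} a leaf, replace the last $\varepsilon$ time units of its edge by two parallel copies. The small number $\varepsilon>0$ is specified in the analysis.
\end{itemize}
When $S_i$ arrives, we delete the leaves that are not predecessors of any point of $S_i$. We split the others until there is one leaf for each point of $S_i$. We then extend each leaf to the end of its new slowed trajectory. The resulting distribution is $\mu_i$.

\subsubsection*{Analysis}

Consider an edge from $a$ to its child $b$. For $t\in[t_a,t_b]$, put $\varphi(t)=t_b-t+\varphi_b$. Let $\lambda=k^{1-1/q}$. We define edge weights and a potential by
\[
W_b=(x_b-\varphi_a)+\lambda\int_{t_a}^{t_b}\Bigl(\frac1k+\omega\bigl(t,\varphi(t)\bigr)\Bigr)dt,
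\qquad
\Psi=\sum_bm_bW_b .
\]
Here $\omega$ refers to the trajectory through $b$. We first show that these weights dominate distances in $X$.

\begin{lemma}\label{lem:dominate}
There is a constant $c_0$ such that the distance between the positions of two leaves is at most $c_0$ times the total weight of the tree path between them.
\end{lemma}
\begin{proof}
Let $\kappa(s)=s(1-s)(96-180s)$. It vanishes at $0$ and $1$, and $\int_0^1\kappa=1$ and $\int_0^1s\kappa(s)\,ds=-1$. For a trajectory $z$ put
\[
Z(t,h)=\int_0^1z(t-sh)\,\kappa(s)\,ds .
\]
This predicts $z(t+h)$ from the past, and the prediction is exact when $z$ is affine. Assign to each node $a$ the point $Z_a=Z(t_a,\varphi_a)$. This is well defined because it depends only on the trajectory up to $t_a$. For a leaf it is the position. It suffices to show $\|Z_a-Z_b\|=O(W_b)$ when $b$ is a child of $a$.

Let $\psi(s)=(1+s)\kappa(s)$. Along the edge, integration by parts gives
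\[
\frac d{dt}Z(t,\varphi(t))=\int_0^1z'(t-s\varphi(t))\,\psi(s)\,ds=\frac1{\varphi(t)}\int_0^1z(t-s\varphi(t))\,\psi'(s)\,ds .
\]
Since $\psi$ vanishes at both ends and has integral $0$, its derivative is orthogonal to affine functions. We may therefore subtract any affine map from $z$ in the last integral. By H\"older's inequality, the derivative has norm $O(\omega(t,\varphi(t))^{1/q})$.

Distinguishing whether $\omega\le1/k$ shows that $\omega^{1/q}\le\lambda(1/k+\omega)$. So $\|Z_b-Z(t_a,x_b)\|$ is at most a constant times the integral term of $W_b$. Finally, $\|Z(t_a,x_b)-Z_a\|=O(x_b-\varphi_a)$ because $z$ is $1$-Lipschitz.
\end{proof}

Suppose now that a leaf $r$ is being extended at unit rate. Dots denote derivatives during this process. Let $a_0,a_1,\dots,a_n=r$ be the path from the root, so that $n\le k$. We abbreviate the subscript $a_i$ by $i$. Put
\[
\theta_i=\frac{\varphi_{i-1}}{x_i}\in(0,1],\qquad\theta=\prod_{i=1}^n\theta_i .
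\]
Then $m_i=\prod_{j\le i}\theta_j^p$. We have $\dot\varphi_{i-1}=\theta_i^{p+1}\dot x_i$, and also $\dot x_n=1$ and $\dot x_i=\dot\varphi_i$ for $1\le i<n$. Hence $\dot x_i=\prod_{j>i}\theta_j^{p+1}$, and
\begin{equation}\label{eq:rates}
m_r=\theta^p,\qquad m_i\dot x_i\le\theta^p,\qquad\dot\Phi=\theta^{p+1}.
\end{equation}

\begin{claim}\label{cl:mass}
The masses of nodes off the path do not decrease. On the path, $-\dot m_i\le p\,\theta^p/x_i$.
\end{claim}
\begin{proof}
For a child $b$ of $a_{i-1}$ we have
\[
m_b^{1/p}x_b=\varphi_0\prod_{j=1}^{i-1}\frac{\varphi_j}{x_j}.
\]
Each factor on the right is nondecreasing, because $\varphi_j$ increases and $x_j-\varphi_j$ is constant. If $b$ is off the path, then $x_b$ is constant. So $m_b$ does not decrease, and neither do the masses below $b$. For $b=a_i$ we get $-\dot m_i\le p\,m_i\dot x_i/x_i$, and we apply \eqref{eq:rates}.
\end{proof}

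The next claim is where the slowing down is used. Let
\[
J=\int_{-1}^{t_r}\frac{\omega(t,\varphi(t))}{\varphi(t)}\,dt,
\]
where the integral runs along the path to $r$.

\begin{claim}\label{cl:J}
$J=O(\theta^{-(q+2)})$.
\end{claim}
\begin{proof}
Write $h=t_r-t$. As we go up the path from $r$, the quantities $\varphi(t)$ and $h$ grow at the same rate along edges, and at $a_{i-1}$ the former is multiplied by $\theta_i$. Hence $\theta h\le\varphi(t)\le h$. In particular, $[t-\varphi(t),t]\subseteq[t_r-2h,t_r]$. By \eqref{eq:mono},
\[
\frac{\omega(t,\varphi(t))}{\varphi(t)}\le2^{q+1}\theta^{-(q+2)}\,\frac{\omega(t_r,2h)}h .
\]
Thus $J\le2^{q+1}\theta^{-(q+2)}Q(t_r)$, and $Q(t_r)\le Q_0$ by Lemma~\ref{lem:slow}.
\end{proof}

When $\theta$ is small, the increase of $\Phi$ is too small to pay for our movement. In that case we use the effective resistance.

\begin{claim}\label{cl:tail}
$\theta^{2k+2}\le2^{q+3}\dot\Phi+\dot R$.
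\end{claim}
\begin{proof}
If $\theta\ge\frac12$, this follows from $\dot\Phi=\theta^{2k+q+5}$. Otherwise $\theta^{2k+2}\le4^{-k}\theta^2$, so it suffices to prove $\dot R\ge4^{-k}\theta^2$.

Let $\hat x_b$ be the analogue of $x_b$ for $p=1$. Let $n_b$ be the number of leaves in the subtree of $b$, and let $d_b$ be the least time difference between the parent of $b$ and such a leaf. Induction from the leaves gives
\[
d_b/n_b\le\hat x_b\le x_b\le d_b .
\]
Let $i\ge2$ and let $b$ be the sibling of $a_i$. Using $\varphi_{i-1}\le\min\{x_i,x_b\}$, we obtain
\[
\frac{\hat x_b}{\hat x_i+\hat x_b}\ge\frac1{n_b}\cdot\frac{x_b}{x_i+x_b}\ge\frac{\theta_i}{2n_b}\ge2^{-n_b}\theta_i .
\]
By the chain rule, $\dot R$ is the product over $i\ge2$ of the squares of the left sides. The numbers $n_b$ sum to at most $k$, and $\theta_1=1$. This gives the claim.
\end{proof}

\begin{lemma}\label{lem:rate}
During an extension, the distribution moves in earthmover distance at rate at most
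\[
c_0\dot\Psi+O(k\lambda)\,(\dot\Phi+\dot R).
\]
\end{lemma}
\begin{proof}
The position of $r$ moves at speed at most $1$. Routing the changes of mass through the tree and using Lemma~\ref{lem:dominate}, we see that the rate is at most $m_r+c_0\sum_b|\dot m_b|W_b$. We write
\begin{equation}\label{eq:split}
\sum_b|\dot m_b|W_b=\dot\Psi+2\sum_{b:\,\dot m_b<0}|\dot m_b|W_b-\sum_bm_b\dot W_b .
\end{equation}

We begin with the middle term. On the edge above $a_i$ we have $\varphi(t)\le x_i$, and the edge has length at most $x_i$. Therefore
\[
\sum_{i=1}^n\frac{W_i}{x_i}\le\sum_{i=1}^n(1-\theta_i)+\lambda\Bigl(\frac nk+J\Bigr)\le\ln\frac1\theta+\lambda(1+J)=O\bigl(\lambda\theta^{-(q+2)}\bigr).
\]
Recall that $p-q-2=2k+2$. By Claim~\ref{cl:mass}, the middle term of \eqref{eq:split} is $O(k\lambda\,\theta^{2k+2})$.

For the last term, only the weights of the $a_i$ and of their siblings change. The weight of the sibling of $a_i$, for $i\ge2$, falls at rate $\dot\varphi_{i-1}=\dot x_{i-1}$, and its mass is at most $m_{i-1}$. By \eqref{eq:rates}, the siblings contribute at most $k\theta^p$ in total.

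In $W_i$, the term $x_i-\varphi_{i-1}$ does not decrease and the range of integration does not shrink. For fixed $t$, the value $\varphi(t)$ grows at rate $\dot x_i$, and \eqref{eq:mono} gives $\partial_h\omega\ge-(q+1)\omega/h$. By \eqref{eq:rates}, the nodes $a_i$ contribute at most $(q+1)\lambda\theta^pJ$ in total. So the last term of \eqref{eq:split} is at most $O(k\,\theta^{2k+2})$.

Since also $m_r\le\theta^{2k+2}$, the lemma follows from Claim~\ref{cl:tail}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:chase}]
During an extension, the masses, $\Phi$ and $R$ are smooth, and $\Psi$ is continuous. Moreover, $\Psi$ is locally Lipschitz except at the finitely many moments when $t_r$ is a corner of the trajectory. Indeed, at all other moments $\omega(t,t_r-t)$ vanishes for $t$ near $t_r$. So Lemma~\ref{lem:rate} can be integrated.

Consider the deletion of a leaf $r$ with parent $a$ and sibling $b$. As $x_r\to\infty$, we have $m_r=O(x_r^{-p})$ and $W_r=O(x_r)$, with constants depending on the tree. Hence $m_rW_r\to0$. Also $\varphi_a\to x_b$. So the first term of $W_b$ vanishes in the limit, and the integrals in $W_a$ and $W_b$ join to form the integral for the merged edge. Thus the distribution, $\Phi$, $R$ and $\Psi$ all converge to their values in the new tree.

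In a split, the changes of these four objects tend to $0$ with $\varepsilon$. For $\Psi$ this follows from dominated convergence. In the $j$th split, we choose $\varepsilon$ so that each change is at most $2^{-j}$.

Summing over all operations, the expected cost is at most
\[
c_0\Psi+O(k\lambda)(\Phi+R+1),
\]
evaluated in the final tree. One leaf of this tree carries an optimal solution, so $\Phi,R\le2\OPT+1$ by Lemma~\ref{lem:slow}. For a child $b$ of $a$ we have $m_bx_b\le m_a\varphi_a$. Since $\varphi\le x$ at every non-root node, induction gives $m_bx_b\le\Phi$. There are fewer than $2k$ edges, and $W_b\le(1+2\lambda)x_b$. Hence $\Psi=O(k\lambda)\Phi$, and the expected cost is $O(k^{2-1/q})(\OPT+1)$.
\end{proof}

\subsection{Lower bound against oblivious adversaries}\label{sec:lb}

A \emph{gadget} is a random chasing instance, with finitely many possible outcomes, that starts with $\{0\}$ and ends with a singleton. Its \emph{value} is the least expected cost of a deterministic online algorithm. Gadgets can be scaled. They can also be concatenated, by translating each one to start where the previous one ends.

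A pair $(u,b)\in X\times\R$ is \emph{feasible at width $j$} if for every $\varepsilon>0$ there is a gadget of width $j$ such that
\begin{itemize}
\item its value is at least $1-\varepsilon$,
\item its expected endpoint is within $\varepsilon$ of $u$, and
\item $E(\OPT)\le b+\varepsilon$.
\end{itemize}
We call $u$ the \emph{drift}. Our goal is to make $(0,b)$ feasible at width $k$ with $b=O(k^{-(2-1/q)})$.

\begin{lemma}\label{lem:run}
Let $(u,b)$ be feasible at width $j$, and let $c,\varepsilon>0$. There is a gadget of width $j$ that always ends at $cu$, has all its points within $\varepsilon$ of the segment $[0,cu]$, and satisfies $E(\OPT)\le cb+\varepsilon$. Every online algorithm pays at least $c-\varepsilon$ for it in expectation, even if it may quit at any time for a price of $c$.
\end{lemma}
\begin{proof}
By scaling, let $c=1$. Concatenate $N$ independent copies of a gadget, each scaled by $1/N$. This preserves the bounds on the value and on $E(\OPT)$. By the law of large numbers, the endpoint concentrates around its mean. Appending the request $\{u\}$ therefore gives a gadget $G$ that always ends at $u$, with arbitrarily small errors in both bounds.

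Let $v$ be the value of $G$, and let $M$ bound the cost of every solution of every outcome of $G$. Concatenate $N'$ independent copies of $G$, each scaled by $1/N'$. All points are now within $O(1/N')$ of the segment. An algorithm that quits during a copy could have finished that copy for at most $M/N'$. If it quits with probability $\pi$, it starts each copy with probability at least $1-\pi$. Its expected cost is therefore at least $(1-\pi)v+\pi(1-M/N')$. It remains to take $N'$ large.
\end{proof}

We call such a gadget a \emph{run} of size $c$ and drift $u$.

For a Hilbert space it suffices to work on a line. There we set $U_j=\R$ and $e_j=1$ for all $j$. In $\ell_q$, let $e_j$ be the $j$th unit vector, and let $U_j$ consist of the vectors whose first $j-1$ coordinates vanish. In both cases, for $u\in U_{j+1}$ and $\eta>0$,
\begin{equation}\label{eq:par}
u\pm\eta e_j\in U_j,\qquad\tfrac12\|u+\eta e_j\|^q+\tfrac12\|u-\eta e_j\|^q=\|u\|^q+\eta^q .
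\end{equation}
Let $P_j(\rho,A)$ be the statement that $(u,f(u))$ is feasible at width $j$ for all $u\in U_j$, where
\[
f(u)=\frac{1+A\|\rho u\|^q}\rho .
\]
The statement $P_1(1,1)$ holds: request singletons along a path from $0$ to $u$ of length $\max\{1,\|u\|\}$.

\begin{lemma}\label{lem:ind}
Let $\rho,A\ge1$ and $0<\delta\le1$. There is a number
\[
g\ge\min\Bigl\{\frac\delta{24},\ \frac1{12}\sqrt{\frac\delta{2\rho}}\Bigr\},\qquad g\le\frac12,
\]
such that $P_j(\rho,A)$ implies $P_{j+1}(\rho',A')$ for
\[
\rho'=\frac{1+g}{1+A\delta^q}\,\rho,\qquad A'=(1+A\delta^q)^{q-1}A .
\]
\end{lemma}
\begin{proof}
Put $\eta=\delta/\rho$, $T=2/\eta$ and $B=\lfloor\min\{\rho,\sqrt T\}\rfloor\ge1$. Fix $u\in U_{j+1}$ with $\|u\|\le3/\rho$.

We build a gadget with two branches, both starting at $0$. At any time, one branch performs an independent run of width $j$, while the other rests at a point that is added to every request. The width is thus $j+1$. If the resting point is at distance at least $c$ from the segment of a run of size $c$, then moving there counts as quitting in Lemma~\ref{lem:run}. The number of runs will be bounded, so their errors $\varepsilon$ can be made negligible and we omit them.

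\emph{Stage 1: separation.} There are $L$ rounds. In each round, the first branch performs a run of size $c=T/L$ and drift $u+\eta e_j$. Then the second performs a run of size $c$ and drift $u-\eta e_j$.

Throughout round $i+1$, the branches are at distance at least $2\eta ic-2c(\|u\|+\eta)$. This is at least $c$ except in a number of initial rounds that is independent of $L$. In each later round the algorithm pays at least $c$ in expectation, because it is either on a branch when that branch starts its run, or has changed branches. As $L\to\infty$, this gives a lower bound of $T$ for the stage. At its end the branches differ by $2\eta Te_j=4e_j$.

\emph{Stage 2: race.} Repeatedly toss a fair coin to select a branch, and let that branch perform a run of size $1$ and drift $u$. Stop when the two branches' numbers of runs in this stage differ by $B$, or after $B^2$ runs. Finally, request only the point of the branch with fewer runs, breaking ties by a coin. We call this branch the survivor.

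Let $n$ be the expected number of runs in Stage 2. Let $\Delta$ be the final difference between the two counts, and let $D=E|\Delta|$. The branches stay at distance at least $4-B\|u\|\ge1$. Each coin selects the algorithm's branch with probability $\frac12$, so the algorithm pays at least $n/2$ in this stage.

By optional stopping, $n=E(\Delta^2)\ge B^2P(|\Delta|=B)$. Also $n\ge B^2P(|\Delta|<B)$, since in that event there are $B^2$ runs. Hence $n\ge B^2/2$, and
\[
B/2\le n/B\le D\le B .
\]

The runs of the survivor, over both stages, have expected total size
\[
\tau=T+\frac{n-D}2\in\Bigl[T,\frac{3T}2\Bigr].
\]
The value of the gadget is at least $T+n/2=(1+g)\tau$, where $g=D/(2\tau)$. This number does not depend on $u$. It satisfies $g\le\rho/(2T)\le\frac12$ and
\[
g\ge\frac B{6T}\ge\frac{\min\{\rho,\sqrt T\}}{12T},
\]
which is the stated lower bound.

By symmetry, each branch survives with probability $\frac12$. So the expected endpoint is $\tau u$. The offline solution follows the survivor. The runs are independent of the coins, so by \eqref{eq:par} its expected cost is at most
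\[
T\Bigl(f(u)+\frac{A\delta^q}\rho\Bigr)+(\tau-T)f(u)\le\tau\,\frac{1+A\delta^q+A\|\rho u\|^q}\rho .
\]
Scale the gadget by $1/((1+g)\tau)$ and put $u'=u/(1+g)$. Since $\rho u=(1+A\delta^q)\rho'u'$, the drift $u'$ is feasible with offline cost
\[
\frac{1+A\delta^q+A\|\rho u\|^q}{(1+g)\rho}=\frac{1+A'\|\rho'u'\|^q}{\rho'} .
\]
This covers every $u'\in U_{j+1}$ with $\|u'\|\le2/\rho$.

If $\|u'\|>2/\rho$, use a run of size $1$ and drift $0$, followed by the request $\{u'\}$. Since $A'(\rho')^{q-1}\ge\rho^{q-1}$, its offline cost satisfies
\[
\frac1\rho+\|u'\|\le2\|u'\|\le\rho^{q-1}\|u'\|^q\le\frac{A'\|\rho'u'\|^q}{\rho'}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gadget}
There is a gadget of width $k$ that always ends at $0$, has value at least $\frac12$, and satisfies $E(\OPT)=O(k^{-(2-1/q)})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:run}, it suffices to prove $P_j(\rho,A)$ for some $j\le k$ and $\rho=\Omega(k^{2-1/q})$. We may assume that $k$ is large. Set
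\[
\delta=(3qk)^{-1/q},\qquad\rho^*=\frac{\delta^{1-2q}}{2\cdot96^2}=\Theta(k^{2-1/q}).
\]
Starting from $P_1(1,1)$, apply Lemma~\ref{lem:ind} until $\rho\ge\rho^*$ or $j=k$. By induction, we always have
\[
A\le(1+2\delta^q)^{(q-1)j}\le e^{2/3}<2 .
\]
While $\rho<\rho^*$ we have $g\ge8\delta^q$. Therefore $\rho'\ge\rho(1+g)/(1+g/4)\ge\rho(1+g/2)$. Each step thus does one of two things:
\begin{itemize}
\item it multiplies $\rho$ by at least $1+\delta/48$, or
\item it adds at least $\sqrt{\delta\rho}/34$ to $\rho$, and hence at least $\sqrt\delta/70$ to $\sqrt\rho$.
\end{itemize}
If $\rho$ reaches $\rho^*$, we are done. Otherwise there are only $O(\delta^{-1}\log k)=o(k)$ steps of the first kind, and so at least $k/2$ of the second. Then $\rho\ge k^2\delta/140^2=\Omega(k^{2-1/q})$.
\end{proof}

On $N$ independent copies of this gadget, every deterministic online algorithm pays at least $N/2$ in expectation. The same then holds for every randomized algorithm, whereas $E(\OPT)=O(Nk^{-(2-1/q)})$. Letting $N\to\infty$ proves the lower bound in Theorem~\ref{thm:chase}.

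\section{The hard \texorpdfstring{$k$}{k}-taxi problem}\label{sec:taxi}

Configurations are multisets, and $+$ and $-$ add or remove one copy of a point. An algorithm is \emph{lazy} if it moves only the taxi that serves the request, and uses a taxi already at the pick-up point whenever there is one. We may assume that all algorithms, online or offline, are lazy. Indeed, a lazy algorithm can simulate any other by serving with the taxi that a minimum matching pairs with the simulated serving taxi. The matching can be chosen to pair coinciding points, and its cost serves as a potential.

\subsection{Almost free sequences}

Let $(s_i,t_i)_{i\ge1}$ be almost free, with the additional taxi starting at $h_0$. Let $T_0$ be the initial configuration together with $h_0$. The schedule of cost zero has $s_i\in T_{i-1}$ and $T_i=T_{i-1}-s_i+t_i$. The following observation is essentially in \cite{CK}.

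\begin{lemma}\label{lem:hole}
The configurations of a lazy algorithm with $k$ taxis have the form $T_i-h_i$, where $h_i\in T_{i-1}-s_i$. Its cost is $\sum_i\|h_i-h_{i-1}\|$. Conversely, every such sequence $(h_i)$ gives a schedule of this cost.
\end{lemma}
\begin{proof}
If $T_{i-1}-h_{i-1}$ contains $s_i$, the request is free and $h_i=h_{i-1}$. Otherwise $h_{i-1}=s_i$, and $h_i$ is the point from which the algorithm fetches a taxi. For the converse, move a taxi from $h_i$ to $h_{i-1}$ if these points differ. The resulting configuration $T_{i-1}-h_i$ contains $s_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Lemma~\ref{lem:hole}, serving an almost free sequence is the same as chasing the sets $T_{i-1}-s_i$, which have at most $k$ points. The algorithm need not know $h_0$ in advance: it is the first pick-up point at which the algorithm has no taxi. The upper bound now follows from Theorem~\ref{thm:chase}.

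For the lower bound, let $w=\lfloor(k+1)/2\rfloor$ and take a chasing instance $S_0=\{0\},S_1,\dots$ of width $w$. Let $h_0=0$, and begin with $k$ rides that bring all taxis to $0$. Divide the $k+1$ taxis of the zero-cost schedule into two groups, each of size at least $w$. For each set $S_j$, issue rides that take the first group into $S_j$ so that it covers every point of $S_j$. Then do the same for the second group.

After these rides, the vacant point of the online algorithm lies in $S_j$. So a taxi algorithm yields an online chasing algorithm of no greater cost. Conversely, let $(y_j)$ be a chasing solution. Keep the vacant point at $y_{j-1}$ while the first group moves, and at $y_j$ while the second group moves. By Lemma~\ref{lem:hole}, this is a taxi schedule of the same cost. The rides do not depend on the algorithm's choices, so the lower bound of Theorem~\ref{thm:chase} for width $w$ applies.
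\end{proof}

\subsection{Lower bound for larger fleets}

\begin{proof}[Proof of Theorem~\ref{thm:fleet}]
Take the gadget of Lemma~\ref{lem:gadget} on the line, with width $w=\lfloor(k+1)/2\rfloor$. Let $M$ bound the cost of every solution of every outcome. Choose points $z_0=0,z_1,z_2,\dots$ so that, for $j\ge1$, all points of the gadget translated by $z_j$ are at distance at least $M$ from the earlier translates and from the initial taxis.

Phase $j$ starts with $k$ rides from $z_{j-1}$ to $z_j$. It continues with an independent copy of the gadget, translated by $z_j$ and converted into rides as in the previous proof. The offline solution first gathers its taxis at $z_0$, at constant cost. It ends phase $j$ with all $k$ taxis at $z_j$, so the opening rides of each phase are free. Its expected cost per phase is $O(k^{-3/2})$.

Consider a lazy deterministic algorithm with $K$ taxis, and condition on the earlier phases. As long as it makes no empty run of length at least $M$ in phase $j$, it brings exactly $k$ taxis to $z_j$ and afterwards uses only these. Up to the first such run, it therefore defines an online chasing algorithm as before. We complete that algorithm arbitrarily if such a run occurs.

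The chasing cost never exceeds $M$. So in either case it is at most the taxi algorithm's cost in the phase. Hence each phase costs at least $\frac12$ in expectation. Averaging over the algorithm's random choices and letting the number of phases grow proves the theorem.
\end{proof}

\section{Conclusion and open problems}\label{sec:concl}

The main question left open is whether $O(k^{3/2})$ is achievable for all taxi sequences on the line or in Euclidean space. A general sequence can leave many relevant positions vacant at once. Our algorithm can follow one vacancy, but several independent copies might vacate the same position, and we do not know how to coordinate them.

For small set chasing in $\ell_q$ with $1<q<2$, the lower bound $\Omega(k^{3/2})$ holds because the space contains a line. It would be interesting to know whether it is tight. One may also ask how the ratio in $d$-dimensional $\ell_\infty$ passes from $k^{3/2}$ to $k^2$ as $d$ grows.

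\end{document}
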